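# The degree of curves on the box variety

Claude

*Autonomous unpublished manuscript*

## Introduction

The box variety $\mathcal B\subset\mathbb P^6$ is the complex surface
$$W_1^2+W_2^2=Z_3^2,\quad W_1^2+W_3^2=Z_2^2,\quad W_2^2+W_3^2=Z_1^2,\quad W_1^2+W_2^2+W_3^2=Z_0^2 .$$
It has 48 nodes. Van Luijk [vL] found 32 conics and 60 elliptic quartics on it, which we call the 92 known curves.

Let $C\subset\mathcal B$ be an irreducible curve of degree $d$ and geometric genus $g$. Freitag and Salvati Manni [FS] wrote $\mathcal B$ as a quotient of a product of modular curves. They deduced $d\le 176+16g$, provided that the normalization map of $C$ is bijective. We remove this hypothesis and lower both constants: *every irreducible curve other than the 92 known ones satisfies*
$$d\le 15(g-1).$$
We also construct a curve of genus 3 and degree 20. So the best constant lies between 10 and 15. We expect it to be 10, but we have not been able to prove this.

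For curves that are smooth at the nodes, García-Fritz and Urzúa [GU] proved $d\le 4g+44$, as Kani had done for smooth curves. This remains the better bound for such curves of large genus. The arguments of [FS] and [GU] need control of the branches through the nodes. Further restrictions on curves of small genus are in [BTV] and [ST]. Our inequality implies the conjecture of Stoll and Testa that the known curves are the only ones with $g\le1$. According to [As], this classification is the subject of a recent preprint of Sato, which we have not seen. Finiteness of the curves with $g\le 1$ on any surface of general type is derived in [GHX] from work of OpenAI on Witt jets. Witt jets with vanishing conditions along the exceptional curves of $\mathcal B$ occur in [As]. We use none of these recent results.

The proof is an arithmetic version of the method of Clemens [Cl] and Voisin [Vo], in which twisted vector fields on a family give a lower bound for the normal bundle of a curve. Following Buium [Bu], we let liftings of Frobenius play the role of vector fields. We work at the prime 5.

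In Sect. 1 we collect facts about the known curves. In Sect. 2 we construct a twisted lifting of Frobenius modulo 25. In Sect. 3 we state the theorem and reduce it to an inequality for each component of a special fibre. This inequality is proved in Sects. 4 and 5. Sect. 6 contains the examples. They are Hecke correspondences on a Shimura curve, a source of curves of large canonical degree that goes back to [ACG].

## 1. The special curves

Let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_5$ and let $K$ be an algebraic closure of $W[1/5]$. We fix an isomorphism $K\cong\mathbb C$.

By [FS, Theorem 2.4] (see also [ST, Sect. 4]) we have $\mathcal B=(X\times X)/G$. Here $X$ is the modular curve of level 8, and $G\cong(\mathbb Z/2)^3$ acts diagonally. The covering $X\to X/G=\mathbb P^1$ is given by $\sqrt c$ and $\sqrt{1\pm c^2}$. Its branch points $0,\infty,\pm1,\pm\mathrm i$ are the vertices of an octahedron. These equations have good reduction outside 2, so blowing up the nodes gives a smooth projective $W$-scheme $\mathcal S$. Let $S$ be its special fibre. The hyperplane class $H$ is the canonical class, and it is the pull-back of $\mathcal O(1,1)$ from $(X/G)^2$.

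The triple $P=(\vartheta_{01}^4,-\vartheta_{00}^4,\vartheta_{10}^4)$ maps $X$ to the line $P_1+P_2+P_3=0$. It ramifies only over the three points $P_k=0$, with index 4. A prime denotes the corresponding object on the second factor, and $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. We choose coordinates $x,y$ with
$$P=(2x,\,-1-x,\,1-x),\qquad P'=(2y,\,-1-y,\,1-y),\qquad \Pi=x-x^3,\quad \Pi'=y-y^3 .$$
The products $Y_k=P_kP'_k=Z_k^4$ are sections of $\mathcal O(4H)$.

Let $E$ be the sum of the 48 exceptional curves. Let $Q$, $B$, $T_k$ be the reduced strict transforms of $x=y$, of $\Pi\Pi'=0$ and of $Y_i=Y_j$, and put $T=T_1+T_2+T_3$. Then $Q$ consists of the 32 conics, while $B$ and $T$ consist of 12 and 48 elliptic curves [FS, Sect. 2]. We call the components of $E,Q,B,T$ *special*, and those of $B,T$ *elliptic*. They are smooth over $W$.

The map $(x,y)$ is étale outside $B\cup E$. Along $B\setminus E$ one obtains local coordinates by extracting fourth roots. Over $x=y=0$ one has, étale locally and up to interchanging $x$ and $y$,
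$$x=c^4t^2,\qquad y=t^2,\qquad E=\{t=0\}. \tag{1.1}$$
There $B,Q,T$ are given by $c=0$, $c^4=1$ and $c^4=-1$. The other nodes arise by permuting the $P_k$. Consequently
$$Q\sim4H-2E,\qquad B\sim 3H-E,\qquad T\sim12H-2E .$$

Special curves meet transversally, and at most two pass through a point of $Q\cup E$. The remaining crossings are of two kinds. Through the smooth cusps pass two components of $B$ and four of $T$. Through the *triple points*, which lie outside $B$, passes one component of each $T_k$. The automorphism group permutes the components of each of $E,Q,B,T$ transitively. This gives the following table for a component $D$.

| $D\subset$ | $H\cdot D$ | $D^2$ | points on $E$ | points on $Q$ | other crossings |
|---|---|---|---|---|---|
| $E$ | 0 | −2 | – | 4 | 6 |
| $Q$ | 2 | −4 | 6 | – | 12 |
| $B$ | 4 | −4 | 8 | 0 | 8 |
| $T$ | 4 | −4 | 4 | 8 | 4, and triple points |

Each conic maps isomorphically to $X/G$, and its six points on $E$ are the vertices of the octahedron.

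## 2. Liftings of Frobenius

On a smooth $W$-scheme, the local liftings modulo 25 of the absolute Frobenius form a torsor under $\mathrm{Fr}^*\Theta$, where $\Theta$ is the tangent bundle of the special fibre. So there is an extension
$$0\to \mathrm{Fr}^*\Theta\to\mathcal F\to\mathcal O\to0$$
whose sections over 1 are the liftings. It is dual to the sheaf of total $p$-differentials [DKRZ]. A lifting $\phi$ sends a function $a$ to $a^5+5\phi(a)$, which defines $\phi(a)$. For the pull-back $\theta^{(5)}$ of a vector field we put $\theta^{(5)}(a)=(\theta a)^5$, and we extend linearly to $\mathcal F$. Always $\phi(ab)=a^5\phi(b)+b^5\phi(a)$.

A *chart* is an affine open subset of $\mathcal S$ with étale coordinates $s_1,s_2$. It gives a basis $m_0,m_1,m_2$ of $\mathcal F$. Here $m_0$ is the lifting $s_j\mapsto s_j^5$, and $m_j=\partial_j^{(5)}$. The canonical connection, which sends a lifting to its differential divided by 5, is given by
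$$\nabla m_0=s_1^4\,ds_1\otimes m_1+s_2^4\,ds_2\otimes m_2,\qquad \nabla m_1=\nabla m_2=0 .$$
A chart is *adapted* to a special curve $D$ if one coordinate, say $s_1$, is an equation of $D$ over $W$. The bases of two such charts are related by
$$m_0'=m_0+g_{01}s_1^5m_1+g_{02}m_2,\quad m_1'=g_{11}m_1+g_{12}m_2,\quad m_2'=g_{21}s_1^5m_1+g_{22}m_2. \tag{2.1}$$
Hence $m_0,s_1^5m_1,m_2$ span a subsheaf $\mathcal F\langle D\rangle$. We define $\mathcal F\langle Q+E\rangle$ in the same way.

Let $\mathcal F_D$ be the rank two bundle attached to the curve $D$. It is the subbundle of $\mathcal F|_D$ spanned by $m_0,m_2$, and the quotient is the fifth power of the normal bundle $N_D$. It is also the quotient of $\mathcal F\langle D\rangle|_D$ by the global section $s_1^5m_1$.

For $o\le5$, a section $\phi$ has *order $o$ along $D$* if $s_1^o$ divides $\phi(s_1)$. The order is *exact* if no higher power does. We use the same words for $W$-points of a curve. If a lifting on a curve has order $o$ at a point, then $\nabla\phi$ vanishes there to order at least $o-1$.

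**2.1 Lemma.** *On $\mathbb P^1$ there is exactly one lifting $\omega$ of order 3 at the four points $c^4=1$. Its exact order is 3 at these points and 1 at $0$ and $\infty$. It has order 2 at no other point. Moreover, $\mathcal F_{\mathbb P^1}(4)$ has a nowhere vanishing section $\chi$ of order 5 at the four points.*

*Proof.* Uniqueness holds because $\deg \mathrm{Fr}^*\Theta=10<12$. Put
$$\omega(c)=2(c-c^9),\qquad \chi=(1+c^4)\,\omega-2c(c^4-1)^3\partial_c^{(5)} .$$
For $\epsilon=c-1$ we have, modulo $\epsilon^5$,
$$\omega(\epsilon)=\omega(c)+\epsilon+2\epsilon^2+2\epsilon^3+\epsilon^4=-\epsilon^3-\epsilon^4,$$
$$\chi(\epsilon)=-\epsilon^3(2+\epsilon)+\epsilon^3(2-4\epsilon)=0 .$$
Both sections are invariant under $c\mapsto \mathrm ic$, and $\omega$ is invariant under $c\mapsto1/c$. Finally $\nabla\omega=2(c^4-1)^2dc\otimes\partial_c^{(5)}$. □

On the $x$-line there is a unique lifting $\phi_k$ of order 3 at $P_k=0$ and of order 4 at $P_i=0$ and $P_j=0$. Indeed, these are 11 interpolation conditions on $H^0(\mathcal O(10))$. Permutations of the $P_k$ permute the $\phi_k$. Counting zeros, we find constants $\gamma,\gamma'$, independent of $k$, with
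$$\phi_i-\phi_j=\gamma\,\Pi^3P_k\,\partial_x^{(5)},\qquad \nabla\phi_k=\gamma'\,\Pi^3P_k^{-1}\,dx\otimes\partial_x^{(5)}. \tag{2.2}$$
Since $x^4dx$ is not exact, $\gamma'\ne0$. So the $\phi_k$ are distinct and $\gamma\neq0$. We let $\phi_k$ act on both $x$ and $y$, and put
$$\psi_k=Y_k\phi_k,\qquad \psi=\psi_1+\psi_2+\psi_3,\qquad h=Y_1+Y_2+Y_3=2+xy .$$
By (2.2), the $\psi_k$ are a basis of $\mathcal F(4H)$ outside $B\cup Q\cup E$. Also $\sum Y_k\nabla\phi_k=0$, so that
$$\nabla\psi=\sum d\log Y_k\otimes\psi_k. \tag{2.3}$$

**2.2 Proposition.** *The section $\psi$ of $\mathcal F(4H)$ is regular and nowhere zero on $S$. In a chart adapted to a special curve $D=\{s_1=0\}$,*
$$\psi=h\,m_0+u\,s_1^{\,o}m_1+v\,m_2 ,$$
*where $o=5$ for $D\subset E$, $o=3$ for $D\subset Q$, and $o=1$ for elliptic $D$. In the last two cases $u$ has no zero on $D$. Moreover, $\psi_k$ has order 1 along $T_k$.*

*Proof.* Regularity and orders can be checked in codimension one. The polynomials $\phi_1(x)$ and $\phi_2(x)+\phi_3(x)$ are odd, so the second is divisible by $x^5$. Hence
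$$\psi(x)=4xy\,\phi_1(x)+2(x+y)\phi_2(x)+Y_3\big(\phi_2(x)+\phi_3(x)\big)$$
lies in the ideal $x^4(x,y)$. Likewise $\psi(y)\in y^4(x,y)$. With $x=s_1^4$ this gives order 1 along $B$. In the coordinates (1.1) it shows that $\psi(t)/t^5$ and $\psi(c)$ are regular at the generic point of $E$. The same parity shows that $\psi_1(x+y)$ and $\psi(x+y)$ vanish on $x+y=0$, which is $T_1$.

Along $Q$ take $s_1=x-y$ and $s_2=x+y$. Both $\psi_k(s_1)$ and $\partial_1\log Y_k$ are divisible by $s_1$. By (2.3), $\partial_1\psi(s_1)$ is divisible by $s_1^2$. So $\psi$ has order 3.

Since $h\ne0$ on $E$, the restriction of $\psi/h$ to an exceptional curve is the lifting $\omega$. Every other special curve $D$ meets $E$, and by Lemma 2.1 the coefficient $u$ is non-zero there. But $u|_D$ is a section of $N_D^{5-o}(4H)$, which has degree zero. So it has no zeros.

It remains to see that $\psi\neq0$ where $h=0$. There (2.2) gives $\psi(x)=\gamma\,\Pi^3P_1P_2(P_2'-P_1')$, and $P_2'-P_1'$ vanishes only where $P_3$ does. So $\psi=0$ would force $\Pi=\Pi'=0$. At such points $h\ne0$. □

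## 3. Reduction modulo 5

**3.1 Theorem.** *Let $C\subset\mathcal B$ be an irreducible curve of degree $d$ and geometric genus $g$, different from the 92 known curves. Then*
$$d\le15(g-1).$$

The reduction of $C$ may contain special curves, and $\mathcal F(4H)$ has negative quotients on them. We therefore work with a subsheaf of a symmetric power. Put
$$\iota(a)=\max(0,\ 2a-36,\ 3a-64,\ 5a-130).$$
The corners of its graph are $(18,0)$, $(28,20)$ and $(33,35)$, and $\iota(60)=170$.

Consider a monomial $s_1^im_0^{a_0}m_1^{a_1}m_2^{a_2}$ with $a_0+a_1+a_2=60$. It is *admissible along* $D=\{s_1=0\}$ if
$$\begin{aligned}
&i\ge\iota(a_1)&&\text{for } D\subset Q,\\
&a_1-i/5\le\min\big(12,\ \tfrac3{10}(60-a_0)\big)&&\text{for } D\subset E,\\
&a_1-i/5\le52&&\text{for elliptic } D .
\end{aligned}$$
For $D=\{s_2=0\}$ the indices are interchanged. The substitutions (2.1) preserve these conditions term by term.

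We define $\mathcal J\subset\mathrm{Sym}^{60}\mathcal F\otimes\mathcal O(260H)$ by local generators.

- Near a point of $Q\cup E$, take a chart adapted to the special curves through the point. The generators are the monomials that are admissible along each of them.
- Near any other point, lying on the elliptic curves $D_1,\dots,D_r$ ($r\le6$), take the product $\mathcal F^{60-8r}\prod\mathcal F\langle D_l\rangle^8$. Each factor is written in a chart adapted to it.

The definitions agree away from the crossings, so they glue. By Proposition 2.2, $\psi^{60}$ is a section of $\mathcal J(-20H)$ near $Q\cup E$.

Let $\bar C$ be the normalization of $C$, and let $\mathcal N$ be the normal sheaf of $\bar C\to\mathcal S_K$ modulo torsion. Then
$$\deg\mathcal N\le2g-2-d .$$
We now attach to $m_0,m_1,m_2$ *values* in $\mathcal N^5$.

Let $\Omega$ be an algebraic closure of $K(C)$. Take a chart that meets the reduction of $C$. Let $R$ be the integral closure in $\Omega$ of the image of its coordinate ring, and let $\hat R$ be the 5-adic completion. The Frobenius map $R/5^{1/5}\to R/5$ is bijective. Hence Fontaine's map $W(\hat R^\flat)\to\hat R$ is surjective, and its kernel is generated by the non-zero-divisor $\xi=5-[5^\flat]$ [BMS, Lemma 3.10, Remark 3.11]. Here $a^\flat$ denotes a compatible system of 5-power roots of $a$.

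So $A=W(\hat R^\flat)/\xi^2$ is a square-zero extension of $\hat R$ by $\xi\hat R$. Since $K$ is algebraic over $W[1/5]$, the ring $A[1/5]$ has a unique compatible structure of $K$-algebra. Since $\bar C$ is smooth, its tautological $\hat R[1/5]$-point lifts to an $A[1/5]$-point over $K$. Let $\tilde s_1,\tilde s_2$ be the coordinates of such a lift. Let $n_1,n_2$ be the images of $\partial_1,\partial_2$ in $\mathcal N$, and put
$$[s_j^\flat]=\tilde s_j+\xi e_j\quad(e_j\in\hat R[1/5]),\qquad n_0=e_1n_1+e_2n_2 .$$
Two lifts differ by a tangent vector of $\bar C$, so $n_0$ does not depend on the lift. The value of $m_j$ is defined to be $n_j^5$.

**3.2 Lemma.** *Fix an absolute value on $\Omega$ that extends the one on $K$, and two charts containing its centre. The two triples of values are related by a matrix over the completed valuation ring which reduces to the transition matrix of $\mathcal F$. If both charts are adapted to $D$, this matrix can be taken of the shape (2.1), with coefficients that reduce to $1$ and to the $g_{jl}$.*

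*Proof.* By functoriality we may replace $\hat R$ by the completed valuation ring. Let $\kappa$ be its residue field. Let $z$ be the $A$-point of $\mathcal S$ that lifts the tautological point and has coordinates $[s_j^\flat]$. For a function $a$ write $z^*a=[a^\flat]+\xi\,\epsilon(a)$. Then $\epsilon(a)$ is integral, and
$$n_0'=n_0-\epsilon(s_1')n_1'-\epsilon(s_2')n_2' .$$
The map $A\to W_2(\kappa)$ sends $\xi$ to 5. It turns $z$ into a point that intertwines the lifting $m_0$ with the Frobenius of $W_2(\kappa)$. Hence $\epsilon(a)^5$ reduces to $m_0(a)$. This agrees with the formula $m_0'=m_0-\sum m_0(s_j')m_j'$.

Suppose that $s_1'=us_1$. The Teichmüller map is multiplicative, and $(s_1')^\flat=u^\flat s_1^\flat$ for a suitable choice of $u^\flat$. So $\epsilon(s_1')=s_1\epsilon(u)$, in agreement with $m_0(s_1')=s_1^5m_0(u)$.

The elements $n_1,n_2$ transform by the Jacobian matrix. Now take fifth powers. The mixed terms in the fifth power of a sum can be absorbed into the largest pure term, at the cost of a factor congruent to 1 modulo 5. □

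We cover $S$ by finitely many open sets on which $H$ is trivial and $\mathcal J$ has generators as above. We arrange that each crossing lies in only one of them. On each set, consider the values of the generators together with $5^rn_1^{300}$ and $5^rn_2^{300}$, for a large integer $r$. By Lemma 3.2, the maximum of their absolute values does not depend on the open set.

The $e_j$ are bounded. So we can replace them by elements of $R[1/5]$ in such a way that, at every absolute value, all the values change by less than $|5|^r\max(|n_1|,|n_2|)^{300}$.

Everything is then defined on a finite covering $C'$ of $\bar C$ over a finite extension of $W[1/5]$. Choose a regular projective model $\mathcal C$ of $C'$ that maps to $\mathcal S$ and on which our finite lists of sections generate invertible sheaves. These sheaves agree in codimension one on the overlaps. So they glue to a line bundle $\mathcal L$ on $\mathcal C$. Its generic fibre is the pull-back of $\mathcal N^{300}(260H)$, because $n_1$ and $n_2$ generate $\mathcal N$.

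Let $\Gamma$ be the normalization of a component of the special fibre, and let $f:\Gamma\to S$ be the induced map. If $f$ is constant, then $\mathcal L|_\Gamma$ is globally generated.

The components with non-constant $f$ induce only finitely many absolute values on the function field of $C$ over a field of definition, and these do not depend on $\mathcal C$. Since $C$ is not special, the equations of the special curves have non-zero absolute value there. We choose $r$ so large that the two added sections are negligible at these absolute values. By Lemma 3.2, taking residues of values then defines a homomorphism
$$q:f^*\mathcal J\to\mathcal L|_\Gamma .$$
A generator has non-zero image exactly when its value is of maximal size at the absolute value belonging to $\Gamma$.

**3.3 Proposition.** *If $f$ is not constant, then $\deg\mathcal L|_\Gamma\ge0$.*

This is proved in the next two sections.

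*Proof of Theorem 3.1.* The bundle $\mathcal L$ has non-negative degree on every component of the special fibre, hence also on the generic fibre. So $300(2g-2-d)+260d\ge0$. □

## 4. Conormal components

In this section $|\cdot|$ is the absolute value belonging to $\Gamma$, and we write $m_j$ for the values. We call $\Gamma$ *conormal* if $f(\Gamma)$ is a special curve $D=\{s_1=0\}$ and $|m_1|>\max(|m_0|,|m_2|)$. Then, up to smaller terms, $m_1$ transforms as a generator of $N_D^5$.

We prove Proposition 3.3 for such $\Gamma$ by using $q$ to map line bundles of non-negative degree into $\mathcal L|_\Gamma$. Such a map is regular wherever it is expressed by local sections of $\mathcal J$, so only the crossings need attention. All degrees on $\Gamma$ are divided by the degree of $\Gamma\to D$.

**4.1 Lemma.** *Proposition 3.3 holds for conormal components over an elliptic curve $D$.*

*Proof.* The residues of $(m_0:s_1^5m_1:m_2)$ define a line bundle quotient $\mathcal M$ of $f^*\mathcal F\langle D\rangle$. The bundle $\mathcal F\langle D\rangle|_D$ is a successive extension of three trivial line bundles, so $\deg\mathcal M\ge0$.

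The maximum of the admissible monomials is attained in $m_1^{52}\mathcal F\langle D\rangle^8$. These products are also admissible along $Q$ and $E$. At a crossing with other elliptic curves $D'$, we may replace eight factors $m_1$ for each $D'$ by pull-backs of vector fields tangent to $D'$. We obtain a non-zero map $f^*(N_D^{260}(260H))\otimes\mathcal M^8\to\mathcal L|_\Gamma$, and $N_D(H)$ has degree zero. □

**4.2 Lemma.** *Proposition 3.3 holds for conormal components over $D\subset Q$.*

*Proof.* Put $\rho=\max(|m_0|,|m_2|)$. The maximum of the admissible monomials is $|s_1|^{\iota(a)}|m_1|^a\rho^{60-a}$ for some $a\in\{18,28,33,60\}$. The factor $s_1^{\iota(a)}m_1^a$ generates $N_D^{5a-\iota(a)}(260H)$. This bundle has degree $160$, $40$, $0$, $0$ respectively.

If $a=60$ attains the maximum, we are done. Otherwise $|s_1^5m_1|<\rho$, and the residues of $(m_0:m_2)$ define a line bundle quotient $\mathcal M$ of $f^*\mathcal F_D$.

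We look for a section of $\mathrm{Sym}^{60-a}\mathcal F_D\otimes\mathcal O(e)$ that is non-zero in $\mathcal M^{60-a}$, with $e$ at most the degree just listed. Crossings with elliptic curves impose no condition. At the six points of $D\cap E$, with $s_2=t$, every monomial $t^jm_0^{a_0}m_2^{a_2}$ of the section must satisfy
$$\beta:=a_2-j/5\le\min\big(12,\ \tfrac3{10}(a+a_2)\big). \tag{4.1}$$

We use the following nowhere vanishing sections.

- The generator $\zeta$ of $\mathrm{Fr}^*\Theta_D$ is a section of $\mathcal F_D(-10)$.
- The section $\psi$ of $\mathcal F_D(8)$ has order 5 at the six points.
- Lemma 2.1, applied to the three axes of the octahedron, gives liftings $\omega_1,\omega_2,\omega_3$. At each of the six points their exact orders are $1,3,3$ in some order.

Let $t$ also denote the section of $\mathcal O(6)$ vanishing at these points. For $a=33,28,18$ we take, respectively,
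$$\psi^{15}\zeta^{12}\ \ (e=0),\qquad \psi^{20}\zeta^{12}\ \ (e=40),\qquad t\,\zeta\,\psi^{20}(\omega_1\omega_2\omega_3)^7\ \ (e=156).$$
The first two clearly satisfy (4.1). In the third, suppose that $m_2$ is taken from $l\le7$ factors of order 1 and from $l'\le14$ factors of order 3. Then $a_2\ge1+l+l'$ and $\beta\le\frac45(1+l)+\frac25l'$. Hence $\beta\le12$ and $\beta-\frac3{10}a_2\le\frac{27}5$, which is (4.1).

It remains to treat the cases in which one of the factors vanishes in $\mathcal M$.

- If $\zeta$ vanishes, then $\mathcal M$ is trivial and generated by $m_0$, and $m_0^{60-a}$ satisfies (4.1).
- If $\psi$ vanishes, then $\deg\mathcal M=18$. At the six points we use $t^{5(48-a)}m_2^{60-a}$. For $a=18,28,33$ this gives the lower bounds $160+756-900$, $40+576-600$ and $486-450$.
- If $a=18$ and some $\omega_k$ vanishes, then $\deg\mathcal M=10$. At the six points $m_0/m_2$ has zeros of total order 14. Using $m_0^{35}m_2^7$ there, we get the lower bound $160+420-35\cdot14$.

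All these bounds are positive. □

**4.3 Lemma.** *Proposition 3.3 holds for conormal components over $D\subset E$.*

*Proof.* We now write $D=\{t=0\}$ with $t=s_2$, so that $|m_2|>\max(|m_0|,|m_1|)$. At the four points of $D\cap Q$ we let $s=s_1$ be an equation of $Q$. Put $\varepsilon=t^5m_2$ and $\lambda=\max(|m_1|,|\varepsilon|)$. The maximum of the admissible monomials is
$$|m_0|^{60}\qquad\text{or}\qquad |m_2|^{12}\lambda^{28}\max(|m_0|,\lambda)^{20}.$$
If it is $|m_0|^{60}$, then $|m_0|>\lambda$. Hence $q(\psi^{60})\ne0$ and we are done.

Otherwise, let $\mathcal M$ and $\mathcal M'$ be the line bundle quotients of $f^*\mathrm{Fr}^*\Theta(-\log D)$ and $f^*\mathcal F\langle D\rangle$ defined by $(m_1:\varepsilon)$ and $(m_0:m_1:\varepsilon)$. Generically, $q$ identifies $\mathcal L|_\Gamma$ with $f^*N_D^{60}\otimes\mathcal M^{28}\otimes\mathcal M'^{20}$. The first factor has degree $-120$. The only conditions to be checked are $i\ge\iota(a_1)$ at the four points.

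Since $D^2\not\equiv0\bmod5$, the bundle $\Theta(-\log D)|_D$ is the non-split extension $\mathcal O(1)^2$ of $\mathcal O(2)$ by $\mathcal O$. For each of the four points take the subbundle $\mathcal O(1)$ that contains $t\partial_t$ there. Their Frobenius pull-backs $\eta_1,\dots,\eta_4$ have degree 5. Near its own point, $\eta_l$ has a generator $\varepsilon+s^5v\,m_1$ with $v$ regular.

*Suppose that neither $\varepsilon$ nor any $\eta_l$ vanishes in $\mathcal M$.* We use $\varepsilon^4(\eta_1\eta_2\eta_3\eta_4)^6$. We multiply it by $\psi^{20}$ if $|m_0|>\lambda$, and by $\varepsilon^{20}$ otherwise. The product is admissible, because $\iota$ has slopes at most 5 and $\iota(18+l)\le3l$ for $l\le20$. The resulting degree is $-120+120=0$.

*Suppose that some $\eta_l$ vanishes in $\mathcal M$.* Then $\deg\mathcal M=5$, and $\varepsilon$ generates $\mathcal M$ at three of the four points. If $|m_0|>\lambda$, then $\mathcal M'$ is trivial and generated by $m_0$, and we get the bound $-120+140-\iota(28)=0$. Otherwise $\mathcal M\subset\mathcal M'$, and we get $-120+240-\iota(48)=10$.

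*Suppose that $\varepsilon$ vanishes in $\mathcal M$.* Then $\deg\mathcal M=10$, so $f^*N_D^{60}\otimes\mathcal M^{28}$ has degree 160. The bundle $\mathcal M'$ is a quotient of $f^*\mathcal F_D$.

- If neither $\omega$ nor $\chi$ vanishes in $\mathcal M'$, the admissible product $s^{20}m_1^{28}\omega^5\chi^{15}$ gives the bound $160-80-60=20$.
- If $\chi$ vanishes, then $\deg\mathcal M'=14$, and we get $160+280-4\,\iota(48)=0$.
- If $\omega$ vanishes, then $\deg\mathcal M'=10$, and $m_0/m_1$ has triple zeros at the four points. The monomial $s^{20}m_1^{28}m_0^{20}$ gives $160+200-4\cdot80=40$. □

## 5. The remaining components

Now let $f$ be non-constant and $\Gamma$ not conormal. Then the largest admissible monomial has the size $\max|m_j|^{60}$. So the residues of $(m_0:m_1:m_2)$ define a line bundle quotient $\mathcal M$ of $f^*\mathcal F(4H)$, and $\mathcal L|_\Gamma$ contains the image of $\mathcal J$ in $\mathcal M^{60}(20H)$.

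The rest of the proof takes place in characteristic 5. We identify sections of $\mathcal F(4H)$ with their images in $\mathcal M$. From now on $|\cdot|$ is the absolute value at a closed point of $\Gamma$, taken in local trivializations. The image of the point in $S$ is called the *centre*. Let $\Phi$ be the largest absolute value of a generator of $\mathcal J$. It suffices to find a non-zero rational section of $\mathcal M^{60}(jH)$, with $j\le20$, that is bounded by $\Phi$ at every point.

Put $\|m\|=\max|m_j|$, and let $\rho_D$ be the corresponding maximum over a basis of $\mathcal F\langle D\rangle$. We abbreviate
$$\rho=\rho_Q,\qquad \nu=\rho_E,\qquad \mu=\rho_{Q+E},$$
so that $\mu\le\nu$ and $\mu\le\rho$. Let $s,t,s_B$ be local equations of $Q,E,B$. We take $s_1=s$ if the centre is on $Q$, and $s_2=t$ if it is on $E$.

A point is *critical* if $\rho_D<\|m\|$ for an elliptic curve $D$. By transversality there is at most one such $D$, and then
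$$\Phi\ge\|m\|^{52}\rho_D^8. \tag{5.1}$$
At a non-critical point with centre outside $Q\cup E$ we have $\Phi=\|m\|^{60}$.

Proposition 2.2 gives $|\psi|^5\le\|m\|^4\rho_D$ for elliptic $D$. Together with the admissibility of $\psi^{60}$ near $Q\cup E$, this shows $|\psi|^{60}\le\Phi$ everywhere. **So we may assume that $\psi=0$ in $\mathcal M$.** Since the coefficients $u$ in Proposition 2.2 are units, we then have
$$|s|^3\nu\le\mu,\qquad |t|^5\rho\le\mu,\qquad |s_D|\,\|m\|\le\rho_D, \tag{5.2}$$
where $s_D$ is an equation of the elliptic curve $D$.

**5.1 Lemma.** *At a non-critical point, $\Phi\ge\mu^{30}\nu^{18}\rho^{12}$.*

*Proof.* Let the centre be on $Q\cap E$. Then $\psi=0$ gives
$$\mu=\max(|m_0|,|t^5m_2|)=\max(|s^3m_1|,|t^5m_2|),$$
$$\nu=\max(|m_1|,|t^5m_2|),\qquad \rho=\max(|m_0|,|m_2|).$$
Use the first expression for $\mu$ twenty times and the second ten times. Whichever terms attain these four maxima, the resulting monomial is admissible.

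On $Q\setminus E$ the bound is $\rho^{42}\|m\|^{18}$. It is attained by $m_l^{42}m_j^{18}$ for some $l\in\{0,2\}$ and some $j$. If an elliptic curve $s_2=0$ passes through the centre, we can take $j\ne2$, since the point is not critical.

On $E\setminus Q$ the bound is $\nu^{48}\|m\|^{12}$. It is attained by $m_1^{48}m_j^{12}$ or $(t^5m_2)^{48}m_j^{12}$ with $j\in\{1,2\}$. If an elliptic curve $s_1=0$ passes through the centre, we can take $j=2$ for the same reason. All these monomials are admissible. □

**5.2 Lemma.** *Proposition 3.3 holds if $f(\Gamma)$ is a special curve $D$ and no critical point has a triple point as centre.*

*Proof.* The line bundle $\mathcal G=\mathcal F_D(4H)/\mathcal O\psi$ has degree 10, 26 or 32 for $D\subset E$, $D\subset Q$ or $D$ elliptic. It maps non-trivially to $\mathcal M$, because $\Gamma$ is not conormal. A local generator has absolute value $\rho_D$.

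By (5.1), (5.2) and Lemma 5.1, the map $f^*(\mathcal G^{60}(20H))\to\mathcal L|_\Gamma$ has poles only over the crossings. Measured on $D$, the pole order is at most 240 at a crossing with $E$, and at most 126 at a crossing with $Q$. It is at most 8 at the other crossings, and zero at triple points. For $D\subset E,Q,B,T$ the table in Sect. 1 gives, respectively,
$$600\ge4\cdot126+6\cdot8,\qquad 1600\ge6\cdot240+12\cdot8,$$
$$2000\ge8\cdot240+8\cdot8,\qquad 2000\ge4\cdot240+8\cdot126+4\cdot8 .\qquad □$$

So we may assume that $f(\Gamma)\not\subset Q\cup E\cup B$. Since $\psi=0$, the derivative $\nabla\psi$ defines a section $M$ of $f^*\Omega^1_S\otimes\mathcal M$. Differentiating the formula of Proposition 2.2 and using (5.2), we obtain the following facts.

- If a vector field $\theta$ is tangent to a special curve $D$, then $|M(\theta)|\le\rho_D$. If it is tangent to $Q$ and $E$, then $|M(\theta)|\le\mu$.
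- We have $|M(\partial_1)|\le\mu^{2/3}\nu^{1/3}$ and $|M(\partial_2)|\le\mu^{4/5}\rho^{1/5}$.
- At a critical point, $|M(\theta)|=\|m\|$ for every $\theta$ transversal to the curve $D$ in question.

The expression
$$w=M(\partial_1)^5m_2-M(\partial_2)^5m_1$$
is a section of $\mathcal M^6(H)$. At a critical point, $|w|\le\|m\|^5\rho_D$. At any point, $|m_1|\le\nu$ and $|m_2|\le\rho$, and hence
$$|w|^{10}\le\max\big(\mu^{100/3}\nu^{50/3}\rho^{10},\ \mu^{40}\nu^{10}\rho^{10}\big)\le\mu^{30}\nu^{18}\rho^{12}.$$
Thus $|w|^{10}\le\Phi$ everywhere. **So we may also assume that $w=0$.**

We make this equation explicit. Write $(\psi_1,\psi_2,\psi_3)=(2a,\,-a-b,\,b-a)$, where $(a,b)\ne(0,0)$, and put
$$\Lambda=a-bx,\qquad R=\Pi\sum\psi_k/P_k=(1+2x^2)\Lambda+3b\Pi,\qquad F=R\,\Pi .$$
Define $\Lambda',R',F'$ with $y$ in place of $x$. By (2.3) and (2.2),
$$M=\frac{2\Lambda\,dx}{\Pi}+\frac{2\Lambda'\,dy}{\Pi'},\qquad F=2\gamma(y-x)(\Pi\partial_x)^{(5)},\qquad F'=2\gamma(x-y)(\Pi'\partial_y)^{(5)}. \tag{5.3}$$
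So $w=0$ means
$$\Lambda^5F'+\Lambda'^5F=0. \tag{5.4}$$
In particular $\Lambda\Lambda'\ne0$. All these expressions come from forms in $P$ and $P'$, and we normalize $\max|P_k|=\max|P_k'|=1$. Renumbering the $P_k$ changes them only by signs. Finally put
$$\Delta_k=\psi_i^2Y_j-\psi_j^2Y_i .$$

**5.3 Lemma.** *Proposition 3.3 holds if some $\Delta_k$ vanishes on $\Gamma$.*

*Proof.* Let $k=1$. Put $A=(b+a)/(b-a)$, $X=(1+x)/(1-x)$ and $X'=(1+y)/(1-y)$. Then $\Delta_1=0$ means $X=AV$ and $X'=A/V$ for some $V$. Here $A\neq0,\infty$, because $f(\Gamma)\not\subset B$. Up to a non-zero factor independent of $x$, the quotient $F/\Lambda^5$ equals
$$r(X)=\frac{X(X-1)\big(A+2(1-A)X-X^2\big)}{(A-X)^5}.$$
In characteristic 5,
$$r(AV)+r(A/V)=\frac{(A^2-1)V}{A^3(1-V)^2}.$$
So (5.4) forces $A^2=1$. Hence $f(\Gamma)$ is a component $D$ of $T_1$, and $ab=0$.

The sections $\psi$ and $\psi_1$ span $\mathcal F_D(4H)$ generically, and $\Gamma$ is not conormal. So $a\ne0$ and $b=0$. At a triple point the $\psi_k$ are a basis, so $|\psi_k|=\|m\|$ for all $k$. Since $\psi_k$ has order 1 along $T_k$, (5.2) gives $|\psi_k|\le\rho_{T_k}$. Thus the point is not critical, and Lemma 5.2 applies. □

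In the remaining case
$$\kappa=\frac{\Delta_1\Delta_2\Delta_3}{\Lambda\Lambda'\,s_B^3\,t^2}$$
is a non-zero rational section of $\mathcal M^4(8H-3B-2E)=\mathcal M^4(E-H)$. So $\sigma=\kappa^{15}s^8t$ is a non-zero rational section of $\mathcal M^{60}(17H)$. The next lemma therefore completes the proof of Proposition 3.3.

**5.4 Lemma.** *At every point, $|\sigma|\le\Phi$.*

*Proof.* Put $\pi=\mu^{1/5}\rho^{4/5}$. By (5.2), $\pi\ge\max(\mu,|t|\rho)$. By Lemma 5.1 and (5.1), it is enough to show
$$|\kappa|\le\mu^3\pi,\qquad\text{and at a critical point}\quad|\kappa|\le\|m\|^3\rho_D. \tag{5.5}$$
We do so in all cases but the last, where we estimate $\sigma$ directly.

*Preparations.* Write $x=z+e$, $y=z-e$ and $\alpha=a-bz=(\Lambda+\Lambda')/2$. Put $G=(F-F')/(x-y)$. Expanding gives
$$\begin{aligned}
G&=(1+3z^2)\alpha+e^2(a-2ae^2+2bz),\\
\Delta_1&=4\big(\alpha(b-az)-abe^2\big),\\
\Delta_3,\ -\Delta_2&=4\big(\alpha(a+bz\pm2az)+e^2b(b\pm2a)\big).
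\end{aligned}\tag{5.6}$$
For $\theta=\Pi\partial_x+\Pi'\partial_y$ we have $M(\theta)=4\alpha$ and $G=-2\gamma\,\theta^{(5)}$. Put $\ell=\max(|a|,|bt^2|)$.

If the centre is on $E$, we number the $P_k$ so that it lies over $x=y=0$. Then $|z|\le|t|^2$ and $|e|=|st^2|$. By (1.1), the field $\theta/t$ is regular and tangent to $Q$, $B$ and $T$. So $|G|\le|t|^5\rho$, and $|G|\le|t|^5\rho_D$ for elliptic $D$. From (5.6) we get, for centres on $E$,
$$|\Delta_1|\le\ell\,|t|^2\max\big(|G|/|t|^4,\ |s^2a|,\ |s^2bz|\big). \tag{5.7}$$

If the centre is not on $Q$, then $|x-y|=|t|^2$. The identity $(y-x)\psi_k=\Lambda P_k'-\Lambda'P_k$ gives
$$(y-x)\Delta_k=2(\Lambda'^2P_iP_j-\Lambda^2P_i'P_j'),\qquad (y-x)R=\Lambda U-3\Lambda'\Pi, \tag{5.8}$$
where $U=\Pi\sum P_k'/P_k$ satisfies $|U|\le|t|^2$. Put
$$p_1^4=\Pi/(y-x),\qquad p_2^4=\Pi'/(x-y),\qquad M_1=\Lambda/p_1,\qquad M_2=\Lambda'/p_2 .$$
Then $|p_1p_2|=|s_B|$. The $M_j$ are values of $M$ on regular vector fields tangent to $E$, so $|M_j|\le\nu=\mu$. Equation (5.4) becomes
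$$M_1^5(u'M_2+3p_1p_2^3M_1)+M_2^5(uM_1-3p_1^3p_2M_2)=0$$
with $|u|,|u'|\le1$. No single term can be strictly the largest, so
$$|M_1|\ge|p_1^3p_2M_2|,\qquad |M_2|\ge|p_1p_2^3M_1|. \tag{5.9}$$

*Case 1: the centre is outside $Q\cup E$.* Up to units, $M_1$ and $M_2$ are the components of $M$ in local coordinates. By (5.8),
$$|\kappa M_1M_2|\le\max(|p_1M_2|,|p_2M_1|)^2\,\max(|p_1p_2M_2|,|M_1|)^2\,\max(|M_2|,|p_1p_2M_1|)^2 .$$
Assume $|M_1|\le|M_2|$. If $|M_1|\ge|p_1p_2M_2|$, this gives $|\kappa|\le|M_1M_2^3|$. Otherwise it gives $|\kappa|\le|p_1p_2M_2^4|$, by (5.9). So
$$|\kappa|\le|M_2|^3\max(|M_1|,|p_2M_2|).$$
This proves (5.5) at non-critical points. It also does so at critical points with $D\subset B$, for then $D$ is the curve $p_2=0$.

At a critical point with $D\subset T$ we have $|M_1|=|M_2|=\|m\|$. By (5.8), $\Delta_1\Delta_2\Delta_3/s_B^4$ is a sextic form in $M$ with regular coefficients. It vanishes on the conormal directions $d\log(Y_i/Y_j)$ of $T_k$. So it is bounded by $\|m\|^5\rho_D$, and (5.5) follows.

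*Case 2: the centre is on $E\setminus Q$.* Assume $|x|\le|y|$, so that $|p_2|=1$. By (5.9), $|\Lambda|\le|\Lambda'|$, and hence $\ell=|\Lambda'|\le\mu$. By (5.8) and (5.9),
$$\frac{|\Delta_2\Delta_3|}{|\Lambda s_B^3|}\le\frac{\max(|p_1M_2|,|M_1|)^4}{|M_1|}\le\mu^3 .$$
With (5.7) we obtain
$$|\kappa|\le\mu^3\max\big(|G|/|t|^4,\ |a|,\ |bz|\big)\le\mu^3\pi .$$
At a critical point we need $|a|,|bz|\le\rho_D$. For $D\subset B$ this holds because $\ell=|M(\Pi'\partial_y)|\le\rho_D$. For $D\subset T$ it holds because $|bz|\le|s_D|\ell\le\rho_D$ and $|\alpha|=|M(\theta)|\le\rho_D$.

*Case 3: the centre is on $Q$.* After renumbering, $x$ and $y$ are finite there. Then $|\Pi|=|\Pi'|=|t|^2$ and $|e|=|st^2|$. Since $\theta$ is tangent to $Q$ and $E$, we have $|\alpha|\le\mu$.

If $|\alpha|<\ell$, then $|bt^2|=\ell$ and $|\Lambda|,|\Lambda'|<\ell$. Hence $|R|=|R'|=\ell$, and (5.3) gives $\ell\le|s|\nu$. So, whether $|\alpha|<\ell$ or not, (5.2) yields
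$$\delta:=\max(|\alpha|,|s|^2\ell)\le\mu .$$
Now (5.6) and (5.7) give
$$|G|\le\delta,\qquad |\Delta_2|,\,|\Delta_3|\le\ell\delta,\qquad |\Delta_1|\le\ell\,|t|^2\pi .$$

Suppose that $|\alpha|=\ell$. Then $|\Lambda|=|\Lambda'|=\ell$, and $|\kappa|\le\ell^3\pi\le\mu^3\pi$. At a critical point the centre is outside $E$, and $D\subset T_k$ for some $k$. There $|\psi_k|\le\rho_D$, and the identity
$$\Delta_k=\psi_k(\psi_j-\psi_i)Y_j+\psi_j^2(Y_j-Y_i)$$
shows $|\Delta_k|\le\ell\rho_D$. So (5.5) holds.

Suppose finally that $|\alpha|<\ell$. The point is not critical, since for a centre outside $E$ both components of $M$ are smaller than $\|m\|$. By (5.4) we have $(2\alpha)^5F'=-2eG\Lambda'^5$, and therefore
$$|\alpha|^5\ell\le|s|\,|\Lambda'|^5\delta .$$
In particular $|\alpha|<|\Lambda'|$, so that $|\Lambda|=|\Lambda'|=|be|=|s|\ell$. Substituting this into the last inequality, we find
$$\delta\le|s|^{3/2}\ell\le|s|^{5/2}\nu .$$
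Moreover $|\kappa|\le|s|^{-2}\ell\,\delta^2\pi\le|s|^{-1}\nu\,\delta^2\pi$. Hence
$$|\sigma|\le|s|^{-7}\nu^{15}\delta^{30}\mu^3\rho^{12}\le|s|^{1/2}\mu^{30}\nu^{18}\rho^{12}\le\Phi .\qquad □$$

## 6. Curves of large degree

**6.1 Theorem.** *For every prime $p\equiv\pm3\bmod8$ the box variety contains an irreducible curve of geometric genus $g=(p^2-3)/2$ and degree $d=4g+8$. In particular, it contains a curve of genus 3 and degree 20.*

*Proof.* Let $\mathcal O$ be a maximal order in the quaternion algebra over $\mathbb Q(\sqrt2)$ that is ramified at $\sqrt2$ and at one real place. Its group of units of norm one, taken modulo $\pm1$, is the triangle group $(3,3,4)$ acting on the upper half plane $\mathbb H$ [Ta]. Let $\mathfrak p$ be the two-sided prime with $\mathfrak p^4=2\mathcal O$, and let $\Gamma_j$ be the principal congruence subgroup of level $\mathfrak p^j$.

By strong approximation, the quotients $\Gamma_j/\Gamma_{j+1}$ for $j=0,1,2,3$ are
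$$\mathbb Z/3,\qquad(\mathbb Z/2)^2,\qquad\mathbb Z/2,\qquad(\mathbb Z/2)^2 .$$
So $\Gamma_1$ is the triangle group $(4,4,4)$. The quotient $\mathbb H/\Gamma_2$ is a sphere with six elliptic points of order 2, at the vertices of an octahedron.

The group $\Gamma_2/\Gamma_4$ embeds in $\mathfrak p^2/\mathfrak p^4$, so it is elementary abelian of order 8. The covering $\mathbb H/\Gamma_4\to\mathbb H/\Gamma_2$ therefore corresponds to a three-dimensional space of even sets of vertices. This space is stable under the tetrahedral group $\Gamma_0/\Gamma_2$. If it contained a set that is not a union of antipodal pairs, then adding translates of this set would produce all three pairs as well. The dimension would then be at least 4. So the space is spanned by the pairs, and the covering is $X\to X/G$.

There is an element $\alpha\in\mathcal O$ of reduced norm $p$ with $\alpha\equiv1\bmod2\mathcal O$. Indeed, $p$ is a norm from $1+2\mathbb Z_2[\zeta_3]$, so such elements exist locally. The norm theorem and strong approximation give a global one.

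Put $\Gamma'=\Gamma_2\cap\alpha^{-1}\Gamma_2\alpha$. For $\beta\in\Gamma'$ we have $\alpha\beta\alpha^{-1}\equiv\beta\bmod\Gamma_4$. So $\tau\mapsto(\tau,\alpha\tau)$ defines a map
$$\mathbb H/\Gamma'\longrightarrow(X\times X)/G=\mathcal B .$$
It is birational onto its image, because already the map to $(\mathbb H/\Gamma_2)^2$ is injective outside a countable set.

The prime $p$ is inert in $\mathbb Q(\sqrt2)$. So $\Gamma'$ is the stabilizer of a point for the transitive action of $\Gamma_2$ on $\mathbb P^1(\mathbb F_{p^2})$. Both projections to $X/G$ have degree $n=p^2+1$, and hence $d=2n$. An element of order two has exactly two fixed points on $\mathbb P^1(\mathbb F_{p^2})$. The Hurwitz formula gives $2g-2=-2n+3(n-2)=n-6$. □

*Remark.* If $\psi$ had non-zero reduction on every component of the special fibre, we could use $\mathcal F(4H)$ in place of $\mathcal J$. This would give $5(2g-2-d)+4d\ge0$, that is $d\le10(g-1)$. The curve of degree 20 attains this value. The gap between 10 and 15 comes from the components on which $\psi$ vanishes, and we do not know how to close it.

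## References

[ACG] Autissier, P., Chambert-Loir, A., Gasbarri, C.: *On the canonical degrees of curves in varieties of general type*, arXiv:1003.3804

[As] Asiryan, V.: *An explicit conditional height bound for perfect cuboids*, arXiv:2612.17510

[BMS] Bhatt, B., Morrow, M., Scholze, P.: *Integral $p$-adic Hodge theory*, Publ. Math. IHÉS **128** (2018)

[BTV] Bruin, N., Thomas, J., Várilly-Alvarado, A.: *Explicit computation of symmetric differentials and its application to quasi-hyperbolicity*, Algebra Number Theory **16** (2022)

[Bu] Buium, A.: *Geometry of $p$-jets*, Duke Math. J. **82** (1996)

[Cl] Clemens, H.: *Curves on generic hypersurfaces*, Ann. Sci. École Norm. Sup. **19** (1986)

[DKRZ] Dupuy, T., Katz, E., Rabinoff, J., Zureick-Brown, D.: *Total $p$-differentials on schemes over $\mathbb Z/p^2$*, arXiv:1712.09487

[FS] Freitag, E., Salvati Manni, R.: *Parametrization of the box variety by theta functions*, Michigan Math. J. **65** (2016)

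[GHX] Guo, B., Hou, L., Xie, S.-Y.: *Entire curves on surfaces of log general type*, arXiv:2612.24584

[GU] García-Fritz, N., Urzúa, G.: *Families of explicit quasi-hyperbolic and hyperbolic surfaces*, arXiv:1804.07671

[vL] van Luijk, R.: *On perfect cuboids*, thesis, Universiteit Utrecht (2000)

[ST] Stoll, M., Testa, D.: *Curves on the surface of cuboids*, arXiv:1009.0388

[Ta] Takeuchi, K.: *Commensurability classes of arithmetic triangle groups*, J. Fac. Sci. Univ. Tokyo Sect. IA **24** (1977)

[Vo] Voisin, C.: *On a conjecture of Clemens on rational curves on hypersurfaces*, J. Differential Geom. **44** (1996)
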